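# Shokurov's smoothness conjecture and the Nash problem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Shokurov's conjecture that a point of an $n$-dimensional complex variety with minimal log discrepancy greater than $n-1$ is smooth. It follows that a normal isolated singularity whose link is the standard contact sphere is smooth. The same method solves the Nash problem for normal surfaces in every characteristic.

## 1. Results

For a closed point $x$ of a pair $(X,\Delta)$, let $\operatorname{mld}_x(X,\Delta)$ be the infimum of the log discrepancies of the divisors over $X$ with centre $x$.

**Theorem A.** *Let $X$ be a normal complex variety of dimension $n$, and let $\Delta\ge0$ be a $\mathbb Q$-divisor with $K_X+\Delta$ $\mathbb Q$-Cartier. If $\operatorname{mld}_x(X,\Delta)>n-1$, then $X$ is smooth at $x$. In particular, $\operatorname{mld}_x(X,\Delta)=n$ if and only if $x$ is a smooth point outside $\operatorname{Supp}\Delta$.*

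This was conjectured by Shokurov [Sho, Conjecture 2]; see also [Amb]. It was known in the following cases:

- dimension at most three, by work of Reid, Markushevich and Kawamata (see [McL]);
- toric varieties (see [Amb]) and quotient singularities;
- local complete intersections [EM];
- cones over Fano manifolds, by the Kobayashi–Ochiai theorem.

Li and Zhou [LZ] proved $\operatorname{mld}_x\le n$ for isolated Fano cones and left the equality case open. Lower semicontinuity, and with it the bound $\operatorname{mld}_x\le n$ in general, was recently proved in [LSC]. We do not use that result. To my knowledge, the characterization of smooth points was open in every dimension $n\ge4$.

**Corollary B.** *A normal isolated complex singularity of dimension $n\ge2$ whose link is contactomorphic to the standard contact sphere is smooth.*

This is due to Mumford for $n=2$, and to McLean for $n=3$, where it was a conjecture of Seidel. McLean [McL, §1] proved that the general case follows from Shokurov's conjecture, so it follows from Theorem A.

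For a birational morphism $Y\to X$ with $Y$ normal and a prime divisor $E\subset Y$, let $N_E$ be the closure, in the arc space of $X$, of the images of the arcs of $Y_{\rm reg}$ centred on $E$.

**Theorem C.** *Let $k$ be algebraically closed of any characteristic. Let $\pi:Y\to X$ be a projective birational morphism of $k$-varieties, where $Y$ has canonical singularities and $K_Y$ is $\pi$-nef. Let $Z\subsetneq X$ be closed, and let $E\subset Y$ be a prime divisor with $\pi(E)\subset Z$. Then $N_E$ is an irreducible component of the space of arcs centred in $Z$.*

*In particular, the Nash map of every normal surface over $k$ is bijective.*

In characteristic zero this is due to Fernández de Bobadilla and Pe Pereira [FP] for surfaces, and to de Fernex and Docampo [dFD16] in general. In positive characteristic, bijectivity was known for special classes, such as minimal and toric singularities and, most recently, rational double points; see [dFW].

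**Method.** Plénat and Popescu-Pampu [PP] use ample divisors supported on an exceptional set to produce functions with prescribed orders. These functions control how arcs specialize. We use their ampleness argument for inequality (6) in the proof of Theorem C. Our proofs have two main ingredients.

1. We add up the orders of a function over all points of a deformed disc and apply the resulting test to a Jacobian. The test then bounds the *dimension* of a family of discs (§4 and Lemma 7). Theorems A and C both come from the case of equality.
2. We use an anti-ample exceptional divisor to prescribe leading forms, and so construct a deformation that moves an arc off the singular locus (§3).

Other ideas are also borrowed. The finite-dimensional spaces of discs are modelled on [Dri]. The additional points of a deformed disc are the "returns" of [FP]. The deformation in §3 is a "sideways deformation" in the sense of [JK]. Sections 4 and 5 were suggested by the characterization of projective space in [CMS].

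Theorem A depends on one recent preprint, by Zheng Xu. Theorem C does not.

**Theorem X** ([ZXu, Theorem 1.1]). *If $P$ is a complex klt Fano variety, there is a nonconstant morphism $\varphi:\mathbb P^1\to P_{\rm reg}$ with $\varphi^*T_P$ globally generated.*

## 2. Two lemmas

Write $K[t]^n_{\le N}$ for the space of vectors of polynomials of degree at most $N$.

**Lemma 1.** *Let $K$ be a field, let $0\le c\le N$, and let $T\subset K[t]^n_{\le N}$ be a linear subspace. Suppose that a polynomial $q$ of degree at least $c$ divides $\det(v_1,\dots,v_n)$ for all $v_i\in T$. Then*
$$\dim T\le n(N+1)-c.$$
*If equality holds, there is a matrix $b=(b_1,\dots,b_n)$ with columns in $T$ such that $\det b=q$ and*
$$K[t]^n_{\le N}=T\oplus T',\qquad T'=\{v\in K[t]^n: b^{-1}v\text{ vanishes at }t=\infty\}.$$

*Proof.* Let $L$ be the $K[t]$-module generated by $T$. If $L$ has rank less than $n$, some projection to $n-1$ coordinates is injective on it. Then $\dim T\le(n-1)(N+1)<n(N+1)-c$.

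Otherwise choose a basis $b_1,\dots,b_n$ of $L$ whose degrees $d_i$ have minimal sum. The leading coefficient vectors are linearly independent, since a relation would let us lower some $d_i$. Hence $\deg\det b=\sum d_i$, and
$$\deg\sum p_ib_i=\max_i(\deg p_i+d_i)\qquad(p_i\in K(t)).$$
Since $T$ generates $L$, every $d_i$ is at most $N$, and $q$ divides $\det b$. Thus
$$\dim T\le\dim L_{\le N}=\sum(N+1-d_i)\le n(N+1)-c.$$

If equality holds, then $T=L_{\le N}$, and $\det b=q$ after rescaling $b_1$. Elements of $T'$ have degree less than $\max d_i\le N$. Splitting $b^{-1}v$ into its polynomial part and a part vanishing at infinity gives the direct sum. ∎

Let $X=\operatorname{Spec}R$ be an $n$-dimensional variety over $k$, and let $K\supset k$ be algebraically closed. Fix an arc $\alpha:R\to K[[t]]$ and a morphism $u:X\to\mathbb A^n$ which is étale at the image of the generic point of $\alpha$.

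A *base* is a complete Noetherian local $K$-algebra $(B,\mathfrak m)$ with residue field $K$. A *deformation* of $\alpha$ over $B$ is a $k$-homomorphism $\gamma:R\to B[[t]]$ reducing to $\alpha$. We write $g(\gamma)$ for the image of $g\in R$, and $\mathfrak b(\gamma)$ for the ideal generated by the image of an ideal $\mathfrak b$.

**Lemma 2.** (a) *A deformation $\gamma$ is determined by $u(\gamma)$. If $A\subset B$ is a local inclusion of bases and $u(\gamma)$ has coefficients in $A$, then $\gamma$ is defined over $A$.*

(b) *Suppose $\mathfrak b(\alpha)\neq0$, and let $N$ be large in terms of $\alpha$, $u$ and $\mathfrak b$. Every deformation $\gamma$ has a "truncation" $\gamma'$, a deformation over the same base, such that:*

- *$u(\gamma')-u(\alpha)$ is polynomial in $t$ of degree at most $N$;*
- *$u(\gamma')\equiv u(\gamma)$ modulo $(\mathfrak m^2,t^{N+1})$;*
- *$\mathfrak b(\gamma')=\mathfrak b(\gamma)$.*

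*Truncation commutes with change of base.*

*Proof.* (a) The ring $\varprojlim(B/\mathfrak m^j)((t))$ consists of two-sided series and contains $B[[t]]$. By étaleness, there is exactly one homomorphism from $R$ to this ring that lifts $\alpha$ and has the prescribed value on $u$. The same holds over $A$. Both assertions follow.

(b) Embed $X$ in $\mathbb A^n\times\mathbb A^l$ with coordinates $(u,y)$. By étaleness there are $G_1,\dots,G_l\in I(X)$ and a polynomial $g_0$ with $g_0I(X)\subset(G_1,\dots,G_l)$, such that $g_0$ and $\delta=\det(\partial G/\partial y)$ are nonzero on $\alpha$. Choose $f_0\in\mathfrak b$ nonzero on $\alpha$. Put $f=\delta f_0$ and $\ell=\operatorname{ord}_tf(\alpha)$.

For $N\ge2\ell$, Weierstrass division gives a unique expression
$$u(\gamma)-u(\alpha)=t^{N+1-2\ell}f(\gamma)^2w+\rho,\qquad\deg\rho\le N.$$
Here $w$ and $\rho$ have coefficients in $\mathfrak m$. Put $u'=u(\alpha)+\rho$. It has the first two required properties.

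We have $G(u',y(\gamma))\equiv0$ modulo $f(\gamma)^2\mathfrak m$, and $\delta(u',y(\gamma))$ is a unit times $\delta(\gamma)$. Tougeron's form of Hensel's lemma gives $y'\equiv y(\gamma)$ modulo $f(\gamma)\mathfrak m$ with $G(u',y')=0$. The element $g_0(u',y')$ is nonzero modulo $\mathfrak m$, so it is a nonzerodivisor. Hence $\gamma'=(u',y')$ lies on $X$.

Since $\gamma'\equiv\gamma$ modulo $\mathfrak m\,\mathfrak b(\gamma)$, Nakayama's lemma gives $\mathfrak b(\gamma')=\mathfrak b(\gamma)$. Compatibility with base change follows from (a) and the uniqueness of the division. ∎

## 3. Moving an arc off the singular locus

In §§3–5 the ground field is $\mathbb C$.

**Proposition 3.** *Let $x$ be a singular point of an affine klt variety $X=\operatorname{Spec}R$, and let $I$ be the ideal of $\operatorname{Sing}X$. There is a holomorphic germ $W:(\mathbb C^2_{s,t},0)\to(X,x)$ such that $I(W)$ is $(s,t)$-primary.*

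*Proof.* By [CXu, Lemma 1] there is a Kollár component over $x$. This is a birational morphism $Y\to X$, an isomorphism away from $x$, whose fibre over $x$ is a prime divisor $E$, with $(Y,E)$ plt and $-E$ relatively ample. Put
$$\mathfrak a_j=\{g\in R:\operatorname{ord}_Eg\ge j\},\qquad \mathcal R=\bigoplus_{j\in\mathbb Z}\mathfrak a_j\tau^{-j},\qquad R_0=\bigoplus_{j\ge0}\mathfrak a_j/\mathfrak a_{j+1}.$$
By ampleness these algebras are finitely generated. The flat family $\mathcal X=\operatorname{Spec}\mathcal R\to\mathbb A^1_\tau$ is $X\times\mathbb G_m$ away from $\tau=0$. Its special fibre $X_0=\operatorname{Spec}R_0$ is klt [LX, §2.4].

**A homogeneous map to $X_0$.** Let $P=\operatorname{Proj}R_0[y_1,y_2]$, with $\deg y_i=1$. The action of $\mathbb G_m$ on the klt cone $X_0\times\mathbb A^2$ is free outside the codimension two set $\{y=0\}$. So $P$ is locally the quotient of a klt slice by a finite group acting freely in codimension one, and $P$ is klt. A homogeneous pluricanonical generator on a klt cone has positive weight, so $-K_P$ is a positive multiple of $\mathcal O(1)$. Thus $P$ is a klt Fano variety.

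Take $\varphi$ as in Theorem X. A general deformation of a free curve avoids a given subset of codimension two [Kol96, II.3.7]. We may therefore assume that $\varphi$ maps into
$$\big(X_{0,\rm reg}\times(\mathbb A^2\setminus0)\big)/\mathbb G_m.$$
Write $\varphi^*\mathcal O(1)=\mathcal O(d)$, with $d>0$. We obtain a homomorphism $R_0\to\mathbb C[s,t]$ multiplying degrees by $d$. The corresponding map $W_0:\mathbb A^2\to X_0$ sends $\mathbb A^2\setminus0$ into $X_{0,\rm reg}$.

The equivariant bundle $W_0^*T_{X_0}$ on $\mathbb A^2\setminus0$ descends to a bundle $\mathcal N$ on $\mathbb P^1$. The Euler sequence
$$0\to\mathcal O\to\mathcal N\oplus\mathcal O(d)^2\to\varphi^*T_P\to0$$
shows that $\mathcal N$ is nef.

**Lifting to $X$.** Give $\tau$ degree $-d$. We extend $W_0$ successively to equivariant maps
$$(\mathbb A^2\setminus0)\times\operatorname{Spec}\mathbb C[\tau]/(\tau^{i+1})\to\mathcal X$$
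over $\mathbb A^1$. The family $\mathcal X\to\mathbb A^1$ is smooth along $X_{0,\rm reg}$, and $\mathbb G_m$ is linearly reductive. So the $i$-th extension exists locally on $\mathbb P^1$, and the local extensions form a torsor under $\mathcal N(id)$. Since $H^1(\mathcal N(id))=0$, a global extension exists.

In the limit we get a homomorphism $\mathcal R\to\mathbb C[s,t][[\tau]]$. It sends $g\in R$ to a series $\sum\tau^ip_i$ with $p_i$ homogeneous of degree $id$. Setting $\tau=1$ defines $W:R\to\mathbb C[[s,t]]$. If $g\in\mathfrak a_j$ has class $\bar g\in\mathfrak a_j/\mathfrak a_{j+1}$, then
$$g(W)=\bar g(W_0)+(\text{terms of degree}>jd).\tag{1}$$
In particular $W(0)=x$.

The initial ideal $\bar I\subset R_0$ defines the special fibre of the closure of $\operatorname{Sing}X\times\mathbb G_m$. This fibre lies in $\operatorname{Sing}X_0$, so $\bar I(W_0)$ is $(s,t)$-primary. By (1), so is $I(W)$. Artin approximation gives a convergent $W$ agreeing with the formal one to any given order. For large order, the ideal $I(W)\subset\mathbb C[[s,t]]$ is unchanged. ∎

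## 4. Discs through a point of maximal log discrepancy

In this section $X\subset\mathbb C^m$ is affine with canonical singularities, and $\omega$ generates its canonical sheaf. We assume that $x$ is a singular point with $\operatorname{mld}_x(X)\ge n$.

Take $W$ from Proposition 3 and put $\alpha(t)=W(0,t)$. Choose $u:X\to\mathbb A^n$ étale at a general point of $\alpha$, and write
$$du_1\wedge\dots\wedge du_n=h\,\omega,\qquad h\in R.$$
After rescaling $t$, the map $\alpha$ is holomorphic near the closed unit disc $\overline{\mathbb D}$, and $u$ is étale at $\alpha(t)$ for $0<|t|\le1$. Put $e=\operatorname{ord}_th(\alpha)$. Fix $N\ge e+n$ large enough for Lemma 2(b) with $\mathfrak b=I$, and let $V=\mathbb C[t]^n_{\le N}$.

For small $v\in V$, the map $u(\alpha)+v$ has a unique lift to $X$ close to $\alpha$ on a fixed annulus around $|t|=1$. Let $\mathcal M\subset V$ be the set of small $v$ for which this lift extends holomorphically to the disc. It is an analytic set, defined by the vanishing of the negative Laurent coefficients.

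We identify points of $\mathcal M$ with the resulting discs $\gamma:\overline{\mathbb D}\to X$. By Cauchy's formula, $\gamma(t)$ is holomorphic in $(\gamma,t)$. The total order of $h$ along a disc is constant:
$$h(\gamma(t))=q_\gamma(t)\,\varepsilon(\gamma,t).$$
Here $q_\gamma$ is monic of degree $e$ with all roots in $\mathbb D$, and $\varepsilon$ is holomorphic and nowhere zero.

**Lemma 4.** *The germ $(\mathcal M,\alpha)$ has an irreducible component $M$ with $\dim M\ge\dim V-e$.*

*Proof.* The truncation $W'$ of $W$ over $\mathbb C[[s]]$ defines a formal curve $v(s)$ in $V$. By étaleness, $u(\alpha)+v(s)$ has a unique lift deforming $\alpha$ with coordinates in $\mathcal O(\overline{\mathbb D})[1/t][[s]]$. Its expansion at $t=0$ is $W'$, so it has no poles. Therefore the formal curve lies in $\mathcal M$, and hence in some component $M$.

The inverse image of $\operatorname{Sing}X$ in $M\times\mathbb D$ is finite over $M$ near $\alpha$. Its base change to the formal curve has ring $\mathbb C[[s,t]]/I(W')$, which has finite length. So this inverse image does not map onto $M$. Thus a general $\gamma\in M$ is a disc in $X_{\rm reg}$. It also lies on no other component of $\mathcal M$.

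Let $t_i$ be the zeros of $h(\gamma)$, with orders $e_i$. Choose disjoint small closed discs $D_i$ around them, each mapped by $\gamma$ into a coordinate chart of $X$. Consider the Banach manifold of maps from $D_i$ to that chart which are continuous on $D_i$ and holomorphic inside.

The derivative at $\gamma$ of composition with $u$ is multiplication by the Jacobian matrix. It is injective, with closed image of codimension $e_i$. So composition with $u$ maps a neighbourhood of $\gamma|_{D_i}$ isomorphically onto a submanifold of codimension $e_i$.

Suppose that $u(\alpha)+v$ is close to $u(\gamma)$ and that its restrictions to the $D_i$ lie in these submanifolds. Then the local lifts glue to the unique lift outside the $D_i$, so $v\in\mathcal M$. Hence, near $\gamma$, the set $\mathcal M$ contains the common zeros of $\sum e_i=e$ holomorphic functions vanishing at $\gamma$. ∎

Let $U\subset\mathcal M$ be a connected complex submanifold and $g:U\times\mathbb D\to X$ the universal disc. For $v_1,\dots,v_n\in T_\gamma U\subset V$ we have
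$$\det\big(v_1(t),\dots,v_n(t)\big)=h(\gamma(t))\,\Theta(t),\qquad\Theta=(g^*\omega)(v_1,\dots,v_n).\tag{2}$$

**Lemma 5.** *The function $\Theta$ is holomorphic on $\mathbb D$. If every disc in $U$ sends $0$ to $x$, then $t^n$ divides $\Theta$.*

*Proof.* Take a resolution $\widetilde X\to X$ which is an isomorphism over $X_{\rm reg}$ and for which the fibre over $x$ is a simple normal crossing divisor. The form $\omega$ is holomorphic on $\widetilde X$, and $g$ lifts to $\widetilde X$ outside codimension two. So $g^*\omega$ is holomorphic.

In the second case, work near a general point of $U\times0$. The lift maps $U\times0$ into a component $\{y_1=0\}$ of the fibre over $x$. Thus $y_1$ pulls back to a unit times a positive power of $t$. Since $\operatorname{mld}_x\ge n$, the form $\omega$ is a holomorphic multiple of
$$y_1^n\,\frac{dy_1}{y_1}\wedge dy_2\wedge\dots\wedge dy_n.$$
The pullback of $dy_1/y_1$ is holomorphic on vector fields along $U$. This gives divisibility by $t^n$ at general points of $U\times0$, and hence at all of them. ∎

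Let $\operatorname{ev}:M\to X$ be $\gamma\mapsto\gamma(0)$, and let $F$ be an irreducible component of $\operatorname{ev}^{-1}(x)$. Locally, $x$ is cut out as a set by $n$ functions, so
$$\dim F\ge\dim M-n\ge\dim V-e-n.\tag{3}$$
Take a general $\beta\in F$ and put $T=T_\beta F\subset V$. By (2) and Lemma 5, the polynomial $t^nq_\beta$ divides every determinant of vectors in $T$. Lemma 1, with $c=e+n$, forces equality throughout (3). It also gives $b_1,\dots,b_n\in T$ with $\det b=t^nq_\beta$, and a splitting $V=T\oplus T'$.

Let $a(\gamma)\in T$ be the projection of $u(\gamma)-u(\beta)$ along $T'$. Identify $T$ with $\mathbb C^r$ using a basis that begins with $b_1,\dots,b_n$. The map $a|_F$ is a local isomorphism at $\beta$, so $\beta$ is isolated in its fibre under
$$p=(\operatorname{ev},a):(M,\beta)\to(X\times\mathbb C^r,(x,0)).$$
Replace $M$ by one of its branches at $\beta$. The source and target are then irreducible of the same dimension, so $p$ is finite and surjective. It is an unramified covering outside a proper analytic subset $\Sigma\supset\operatorname{Sing}X\times\mathbb C^r$.

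Put $\xi(\gamma)=\frac{d\gamma}{dt}(0)$. This is a holomorphic map $M\to\mathbb C^m$, with $\xi(\gamma)$ tangent to $X$ at $\gamma(0)$. On $M\setminus p^{-1}\Sigma$, let $\partial_i$ be the lift of $\partial/\partial a_i$. It keeps $\gamma(0)$ fixed, so $\partial_i\xi\in T_{\gamma(0)}X$. We claim that
$$\omega(\partial_1\xi,\dots,\partial_n\xi)=\varepsilon(\gamma,0)^{-1}.\tag{4}$$

As an element of $V$, the tangent vector $\partial_i$ is some $v_i\in b_i+T'$. Hence $\det(v_1,\dots,v_n)/\det b$ tends to $1$ at infinity, and $\det(v_1,\dots,v_n)$ is monic of degree $e+n$.

On the other hand, $\partial_i\gamma(t)=t\,\partial_i\xi+O(t^2)$. So in (2),
$$\Theta=t^n\,\omega(\partial_1\xi,\dots,\partial_n\xi)+O(t^{n+1}).$$
By Lemma 5 the determinant is divisible by $t^nq_\gamma$, which is also monic of degree $e+n$. The two are therefore equal. Thus $\varepsilon\Theta=t^n$, which proves (4).

## 5. Proof of Theorem A

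**Proposition 6.** *If $X$ is canonical, $K_X$ is Cartier and $\operatorname{mld}_x(X)\ge n$, then the analytic germ $(X,x)$ has a smooth finite cover which is étale in codimension one.*

*Proof.* We may assume that $x$ is singular and use the notation of §4.

**Step 1: a nonvanishing determinant.** The $n$-fold fibre product $M\times_X\dots\times_XM$ is finite over $X\times\mathbb C^{rn}$. Let $M_n$ be the normalization of the union of its components of dimension $n+rn$, and let $\xi_j$ be the pullback of $\xi$ from the $j$-th factor. The function
$$\delta=\omega(\xi_1,\dots,\xi_n)$$
is holomorphic over $X_{\rm reg}$. The complement has codimension at least two, so $\delta$ extends to $M_n$. We show that it is nonzero at some point over $x$.

Choose a curve germ $c:(\mathbb C_s,0)\to(X,x)$ such that $(c\times\mathrm{id})^{-1}\Sigma$ is a proper subset. For general small $a^0\in\mathbb C^r$, this subset is contained in $\{s=0\}$ near $(0,a^0)$. After replacing $s$ by a power, $c\times\mathrm{id}$ lifts there to a holomorphic map $\sigma(s,a)$ into $M$. Indeed, it lifts for $s\ne0$ by covering theory, and the lift extends by Riemann's theorem.

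Consider the map
$$(s,a^{(1)},\dots,a^{(n)})\mapsto\big(\sigma(s,a^{(1)}),\dots,\sigma(s,a^{(n)})\big).$$
For $s\neq0$ it lands where the fibre product is étale over $X_{\rm reg}\times\mathbb C^{rn}$. It therefore lifts to $M_n$, and the pullback $D$ of $\delta$ is holomorphic. By multilinearity and (4),
$$\frac{\partial^nD}{\partial a^{(1)}_1\cdots\partial a^{(n)}_n}(s,a,\dots,a)=\varepsilon(\sigma(s,a),0)^{-1}.$$
This holds for $s\ne0$, and by continuity for $s=0$. So $D$ does not vanish identically on $\{s=0\}$. Hence $\delta(y)\ne0$ for some $y\in M_n$ over $x$.

**Step 2: a cover with trivial tangent bundle.** Take a branch at $y$ of the fibre of $M_n\to\mathbb C^{rn}$. It has dimension $n$ and is finite over $(X,x)$. Let $Z$ be its normalization in a Galois closure over $X$, and let $G$ be the Galois group. Write $Z^\circ$ for the inverse image of $X_{\rm reg}$.

By Step 1, the sections $\xi_j$ trivialize the pullback $\mathcal T$ of the tangent bundle to $Z^\circ$. By normality, the sections of $\mathcal T$ form a free module of rank $n$ over the local ring of $Z$. The group $G$ acts on this module semilinearly. By averaging, the module has a basis spanning a $G$-stable complex vector space $\Lambda$. Put $H=\ker(G\to GL(\Lambda))$.

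If $g\in G$ fixes $z\in Z^\circ$, it acts trivially on the fibre $\mathcal T_z$, because $\mathcal T$ is pulled back from $X$. Evaluation $\Lambda\to\mathcal T_z$ is an equivariant isomorphism, so $g\in H$.

Consequently $X_1=Z/H\to X$ is étale over $X_{\rm reg}$, and $X_1$ is canonical. The basis of $\Lambda$ descends to vector fields $\theta_1,\dots,\theta_n$ on $X_1$ for which $\omega(\theta_1,\dots,\theta_n)$ is a unit.

**Step 3: $X_1$ is smooth.** This is a known case of the Lipman–Zariski conjecture [GKKP], and we recall the argument. The flows of the $\theta_i$ preserve $\operatorname{Sing}X_1$. They lift to the normalized blow-up of this set and preserve each exceptional divisor. Along such a divisor, $\theta_1\wedge\dots\wedge\theta_n$ vanishes, so $\omega$ has a pole. Since $X_1$ is canonical, no such divisor exists, and $\operatorname{Sing}X_1$ is empty. ∎

*Proof of Theorem A.* We may assume $n\ge2$.

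First let $X$ be terminal and $\Delta=0$. On the index one cover, the minimal log discrepancy at a point over $x$ is an integer, and is at least $\operatorname{mld}_x(X)$ [KM, 5.20]. So it is at least $n$, and Proposition 6 applies. Thus $(X,x)$ has a smooth finite cover étale in codimension one. This cover is simply connected over $X_{\rm reg}$, hence Galois. Therefore $(X,x)\cong(\mathbb C^n/G,0)$, where $G$ is a finite linear group without pseudo-reflections.

Suppose $1\neq g\in G$ has eigenvalues $\exp(2\pi\sqrt{-1}\,w_j)$, with $0<w_j\le1$. The monomial valuation with weights $w_j$ is integer valued on $X$, is centred at $x$, and has log discrepancy $\sum w_j$. Hence $\operatorname{mld}_x(X)\le\sum w_j$. At least two eigenvalues differ from $1$, so the sums for $g$ and $g^{-1}$ add up to at most $2n-2$. This contradicts $\operatorname{mld}_x(X)>n-1$. So $G$ is trivial and $x$ is smooth.

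In general, $(X,\Delta)$ is log canonical near $x$. Take a $\mathbb Q$-factorial dlt modification, followed by a terminalization of the underlying variety [Kol13, §1.4]. This gives a projective birational morphism $\mu:Y\to X$, with $Y$ terminal and $\mathbb Q$-factorial, such that
$$K_Y+\Delta_Y=\mu^*(K_X+\Delta),\qquad\Delta_Y\ge0.$$
Every closed point $y\in\mu^{-1}(x)$ satisfies $\operatorname{mld}_y(Y)\ge\operatorname{mld}_x(X,\Delta)>n-1$. So $Y$ is smooth along the fibre.

If the fibre contained a curve, blowing up that curve would give a divisor centred at $x$ with log discrepancy at most $n-1$. Thus the fibre is finite. By Zariski's main theorem, $\mu$ is an isomorphism near $x$, so $x$ is smooth.

For the last assertion of the theorem, note that the blow-up of a smooth point has log discrepancy $n-\operatorname{mult}_x\Delta$. ∎

## 6. Proof of Theorem C

We may assume that $X=\operatorname{Spec}R$, of dimension $n$, and that $Y$ is the blow-up of an ideal $\mathfrak b$. Let $\widetilde\alpha$ be the generic arc of $Y_{\rm reg}$ centred on $E$, and let $L$ be its residue field. Then $\alpha=\pi\widetilde\alpha$ is the generic point of $N_E$. By the valuative criterion it also has residue field $L$. For $g\in R$ we have $\operatorname{ord}_tg(\alpha)=\operatorname{ord}_Eg$. We regard $\alpha$ as an arc over $K=\overline L$.

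Choose a generically étale $u:X\to\mathbb A^n$, and let $\Gamma$ be the divisor of $du_1\wedge\dots\wedge du_n$ on $Y$. It is effective, $\mathbb Q$-Cartier and $\pi$-nef. Let $e$ be its coefficient along $E$. Fix $N\ge e$ large enough for Lemma 2(b), and put $m=n(N+1)-e$.

**Lemma 7.** *Let $\gamma$ be a deformation of $\alpha$ over a base $A$ which is a domain. Suppose that $u(\gamma)-u(\alpha)$ is polynomial of degree at most $N$, and that its coefficients generate $\mathfrak m_A$. Then $\dim A\le m$.*

*Proof.* Put $\Phi=\operatorname{Frac}A$. Let $\mathfrak q$ range over the monic irreducible polynomials in $\Phi[t]$ that divide some distinguished polynomial of $A[t]$. Let $O_{\mathfrak q}$ be the $\mathfrak q$-adic completion of $\Phi[t]$. Weierstrass division gives homomorphisms $A[[t]]\to O_{\mathfrak q}$.

For $0\ne g\in R$, the series $g(\gamma)$ is a unit times a distinguished polynomial of degree $\operatorname{ord}_Eg$. Hence each map $R\to O_{\mathfrak q}$ is injective, and
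$$\sum_{\mathfrak q}\deg\mathfrak q\cdot\operatorname{ord}_{\mathfrak q}g=\operatorname{ord}_Eg\qquad(g\in k(X)^*).\tag{5}$$
By properness, each $\operatorname{Spec}O_{\mathfrak q}\to X$ lifts to $Y$. For a $\mathbb Q$-Cartier divisor $D$ on $Y$, put
$$D\cdot\gamma=\sum_{\mathfrak q}\deg\mathfrak q\cdot\operatorname{ord}_{\mathfrak q}D.$$
The sum is finite, because some nonzero $g\in R$ vanishes on $\operatorname{Supp}D$.

**The ampleness argument of [PP].** If $D$ is Cartier and globally generated, choose a rational function $g$ such that $D+\operatorname{div}g$ is effective and does not contain $E$. By (5),
$$D\cdot\gamma\ge-\operatorname{ord}_Eg=\operatorname{coeff}_ED.$$
The inequality extends to ample divisors by taking multiples, and to $\pi$-nef divisors by taking limits. In particular
$$\Gamma\cdot\gamma\ge e.\tag{6}$$

**Derivations.** The module of continuous $K$-derivations of $A$ has rank at least $\dim A$. Indeed, in a presentation of $A$ as a quotient of a power series ring, the Jacobian matrix has rank over $\Phi$ at most the height of the defining ideal.

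The map $\partial\mapsto\partial(u(\gamma))$ is $A$-linear and injective. So its image spans a subspace $T\subset\Phi[t]^n_{\le N}$ of dimension at least $\dim A$. Each $\partial$ extends compatibly to $A[[t]]$ and $O_{\mathfrak q}$, with $\partial t=0$. We claim that, for any $n$ derivations,
$$\operatorname{ord}_{\mathfrak q}\det\big(\partial_iu_j(\gamma)\big)\ge\operatorname{ord}_{\mathfrak q}\Gamma.\tag{7}$$

Let $\eta$ generate $\mathcal O(rK_Y)$ on an affine open set $Y_0$ containing the image of $\operatorname{Spec}O_{\mathfrak q}$. Write $(du_1\wedge\dots\wedge du_n)^{\otimes r}=g\eta$, so that $g$ defines $r\Gamma$. The ring $O_{\mathfrak q}$ is regular and $k$ is perfect. By Néron–Popescu desingularization, $\operatorname{Spec}O_{\mathfrak q}\to Y_0$ therefore factors through a smooth $k$-variety $U$. The map $U\to Y_0$ is dominant.

The valuation of a prime divisor of $U$ restricts to a trivial or divisorial valuation of $k(Y)$. So its local ring dominates the local ring of a point of codimension at most one on a normal model over $Y_0$. The model is smooth at that point, and $\eta$ is regular there because $Y$ is canonical.

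Thus $\eta$ pulls back to a section of $(\Omega^n_U)^{\otimes r}$ that is regular in codimension one, hence everywhere. Pull it back to $O_{\mathfrak q}$ and pair it with $(\partial_1\wedge\dots\wedge\partial_n)^{\otimes r}$. This gives $\det(\partial_iu_j(\gamma))^r\in gO_{\mathfrak q}$, which is (7).

By (6) and (7), all determinants of vectors in $T$ are divisible by $\prod\mathfrak q^{\lceil\operatorname{ord}_{\mathfrak q}\Gamma\rceil}$, a polynomial of degree at least $e$. Lemma 1 gives $\dim T\le m$. ∎

**Proposition 8.** *Let $K_0\subset K$ be a finite extension of $L$. Every morphism $W:\operatorname{Spec}K_0[[s,t]]\to X$ with $W(0,t)=\alpha$ lifts to $Y$ after extending scalars to $K$.*

The genericity of $\alpha$ is essential: in positive characteristic the corresponding statement for wedges over $k$ fails [Reg12].

*Proof.* **An $m$-dimensional family on $Y$.** Choose étale coordinates $y_1,\dots,y_n$ near the generic point of $E$, with $E=\{y_1=0\}$. The matrix $J=(\partial u/\partial y)(\widetilde\alpha)$ has determinant of order $e$. So there are $p_1,\dots,p_m\in K[t]^n$ such that the $Jp_i$ are linearly independent modulo $t^{N+1}$.

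Define a deformation $\widetilde\alpha_z$ over $K[[z]]=K[[z_1,\dots,z_m]]$ by
$$y(\widetilde\alpha_z)=y(\widetilde\alpha)+\sum z_ip_i.$$
Let $\alpha_z=\pi\widetilde\alpha_z$, with truncation $\alpha_z'$. By Lemma 2(b), the coefficients of $u(\alpha'_z)-u(\alpha)$ generate the ideal $(z)$. The ideal $\mathfrak b(\alpha_z')=\mathfrak b(\alpha_z)$ is principal, since $\alpha_z$ lifts to $Y$.

**Spreading $W$ over this family.** The series $y_1(\widetilde\alpha)$ has a simple zero, so $y_1(\widetilde\alpha_z(\lambda))=0$ for some $\lambda\in(z)$. Then $\widetilde\alpha_z(t+\lambda)$ is a $K[[z]]$-point of the integral scheme of arcs of $Y_{\rm reg}$ centred on $E$. Its closed point maps to the generic point. It is therefore obtained from $\widetilde\alpha$ by a $k$-embedding $\iota:L\to K[[z]]$, which reduces to the inclusion $L\subset K$.

The algebra $K_0\otimes_{L,\iota}K[[z]]$ is finite and free over $K[[z]]$. It maps onto $K$ by the inclusion $K_0\subset K$ and $z\mapsto0$. Let $S$ be its quotient by a minimal prime contained in the kernel of this map. Then $S$ is a base, is a domain, and contains $K[[z]]$.

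Map the coefficients of $W$ to $S$ and put $\gamma=W(s,t-\lambda)$. This is a deformation of $\alpha$ over $S[[s]]$. It reduces to $\alpha_z$ modulo $s$, and to $W$ modulo $\mathfrak m_S$.

**Comparing dimensions.** Let $\gamma'$ be the truncation of $\gamma$. Let $A\subset S[[s]]$ be the image of the power series ring over $K$ whose variables map to the coefficients of $u(\gamma')-u(\alpha)$. By Lemma 2(a), $\gamma'$ is defined over the domain $A$. By Lemma 7, $\dim A\le m$.

Reduction modulo $s$ carries $\gamma'$ to $\alpha_z'$, so it maps $A$ onto $K[[z]]$. This ring has dimension $m$, so the map is an isomorphism. Therefore $\mathfrak b(\gamma')$ is principal, and so is $\mathfrak b(\gamma)$. Reducing modulo $\mathfrak m_S$, we find that $\mathfrak b(W)\subset K[[s,t]]$ is principal and nonzero. Hence $W$ lifts to the blow-up $Y$. ∎

*Proof of Theorem C.* Suppose that $N_E$ is strictly contained in an irreducible closed set $N'$ of arcs centred in $Z$. The generic point of $N_E$ is a stable point of the arc space [dFD20]. Reguera's curve selection lemma [Reg06, Corollary 4.8], valid over perfect fields, then gives a finite extension $K_0/L$ and a wedge $W:\operatorname{Spec}K_0[[s,t]]\to X$ with special arc $\alpha$ and generic arc in $N'\setminus N_E$.

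By Proposition 8, $W$ lifts to $Y$ over $K$. The lift sends the closed point to the generic point of $E$. It therefore sends the prime $(t)$ to the generic point of either $E$ or $Y$. The second case is excluded, because $(t)$ maps into $Z$. So the generic arc lies in $N_E$, a contradiction.

For a normal surface, take $Y$ to be the minimal resolution and $Z=\operatorname{Sing}X$. The essential divisors are the exceptional curves $E$, and the distinct irreducible sets $N_E$ cover the space of arcs centred in $Z$. Each of them is a component, so the Nash map is bijective. ∎
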